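\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

\def\B{\mathbb B}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Im{\operatorname{Im}}
\def\ord{\operatorname{ord}}
\def\Aut{\operatorname{Aut}}

\begin{document}

\title[Fourier--Jacobi expansions and arithmeticity]
{Fourier--Jacobi expansions and arithmeticity of ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integrality of Fourier--Jacobi expansions detects the arithmeticity of a non-uniform lattice in $SU(n,1)$, $n\ge2$. If the lattice is not arithmetic, we find a proper subvariety of the boundary outside which, for every non-constant automorphic form, the first $T$ coefficients cannot all be algebraic numbers of logarithmic size $T^{o(1)}$. No hypergeometric or geometric description of the lattice is needed.
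\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1883, E.~Picard \cite{Picard} inverted the period map of the curves
$$
  y^3=x(x-1)(x-\lambda_1)(x-\lambda_2)
$$
and found that $\lambda_1$ and $\lambda_2$ are automorphic functions on a two-dimensional ball. They are quotients of powers of theta constants (see \cite{Shiga}), and so they inherit the integrality properties of theta series. Picard's group is arithmetic. A century later, Deligne and Mostow \cite{DM} showed that other cyclic covers of the line lead to non-arithmetic lattices, some of which have cusps. More examples were found in \cite{DPP}. The question considered here is whether automorphic forms on a non-arithmetic lattice can have integral expansions too.

The precise setting is the following. Let $n\ge2$, and let $G\simeq SU(n,1)$ be the special unitary group of the form
$$
  h(v)=|v_1|^2+\dots+|v_{n-1}|^2-\Im(v_0\bar v_n)
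$$
on $\C^{n+1}$. Through $v=(w,z,1)$, it acts on the ball
$$
  \B=\{(w,z)\in\C\times\C^{n-1}:\ \Im w>|z|^2\}.
$$
The unipotent elements fixing the boundary point $\infty$ form the group $N$ of maps
$$
  \nu(a,s):(w,z)\mapsto(w+2i\,z\cdot\bar a+i|a|^2+s,\ z+a),
  \qquad a\in\C^{n-1},\ s\in\R.
$$
Let $\Gamma\subset G$ be a lattice with a cusp at $\infty$, scaled so that $\nu(0,s)\in\Gamma$ exactly when $s\in\Z$. The vectors $a$ that occur in $\Gamma\cap N$ form a lattice $\Lambda$, and $A=\C^{n-1}/\Lambda$ is an abelian variety.

An \emph{automorphic form} of weight $k\in\Z$ is a meromorphic function $F$ on the cone $h(v)<0$ that is $\Gamma$-invariant and homogeneous of degree $-k$. We identify it with $f(w,z)=F(w,z,1)$. Its restriction to the complex geodesic $\D_a=\{z=a\}$ is
$$
  f_a(\tau)=f(\tau+i|a|^2,a),\qquad \Im\tau>0,
$$
which we also regard as a function of $q=e^{2\pi i\tau}$. If $f$ is holomorphic, with Fourier--Jacobi expansion $\sum\vartheta_m(z)e^{2\pi imw}$, then
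$$
  f_a=\sum_{m=0}^\infty\vartheta_m(a)e^{-2\pi m|a|^2}q^m.
$$
The coefficients are thus the normalized values of the theta functions $\vartheta_m$ at $a$.

For a Laurent series $g=\sum c_mq^m$ with algebraic coefficients, let $d_T$ be the least positive integer such that $d_Tc_m$ is an algebraic integer for all $m\le T$. We measure $g$ by its \emph{size}
$$
  S_g(T)=\log\max\bigl\{d_T,\ |\sigma(d_Tc_m)|:\ m\le T,\
  \sigma\in\operatorname{Gal}(\overline\Q/\Q)\bigr\}.
$$
On congruence subgroups of unitary groups over imaginary quadratic fields, Shimura \cite{Shimura} studied the forms whose theta coefficients have algebraic normalized values at the torsion points $a$ of $A$. For such a form, $f_a$ is an elliptic modular form on a congruence subgroup with algebraic coefficients. Hence $S_{f_a}(T)=O(\log T)$ at every torsion point.

We prove that this behavior is confined to arithmetic groups. If $\Gamma$ is not arithmetic, there is a finite union $\Sigma\subset A$ of translates of proper abelian subvarieties such that
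\begin{equation}\label{eq:main}
  S_{f_a}(T)\ge T^\delta\qquad\text{for some $\delta>0$ and all large $T$,}
\end{equation}
whenever $f$ is non-constant, $a\notin\Sigma$, and $f_a$ has algebraic coefficients. The set $\Sigma$ does not depend on $f$, and for $n=2$ it is finite. (See Theorem \ref{thm:main} in Section \ref{sec:cusp}.)

The earlier results of this kind known to us concern one variable. Wolfart \cite{Wolfart} showed that infinitely many primes occur in the denominators of automorphic forms on non-arithmetic triangle groups with a cusp, and Movasati and Shokri \cite{MS} determined the primes of integrality for such groups. These arguments use the hypergeometric equation. Calegari, Dimitrov and Tang \cite{CDT} proved that bounded denominators single out the congruence forms among modular forms on subgroups of finite index in $SL(2,\Z)$. There the group is arithmetic from the outset. For an arbitrary lattice in $SU(n,1)$, neither an explicit differential equation nor a family of varieties is known to be available, and our proof uses neither. On the other hand, our conclusion is weaker than Wolfart's. We do not show that infinitely many primes divide the denominators, and the exponent $\delta$ is small.

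The idea is to compare the series $f_a(\zeta^jq)$, where $\zeta$ is a root of unity of prime order $p$. A differential equation for $f_a$ forces many congruences, modulo powers of $\zeta-1$, among the monomials in these series. If the monomials are linearly independent, the coefficients must therefore be large. This is carried out in Section \ref{sec:approach}. The comparison of the $p$-adic and complex sizes of a determinant goes back to Dwork \cite{Dwork}, and translates of a given form also supply the auxiliary functions in \cite{CDT}. In Section \ref{sec:geodesic} we obtain the independence from theorems of Ratner and Margulis. The set $\Sigma$ comes from the finiteness theorem of Baldi and Ullmo \cite{BU} and of Bader, Fisher, Miller and Stover \cite{BFMS}. In Section \ref{sec:cusp} we construct the differential equation and prove \eqref{eq:main}.

\section{Differential-equation approach}\label{sec:approach}

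Let $\theta=q\,d/dq$. We call a convergent power series \emph{regular} if it belongs to a finitely generated $\C$-algebra of convergent power series that is stable under $\theta$. Equivalently, it is a polynomial in the components of a convergent solution $x=(x_1,\dots,x_r)$, $r\ge1$, of a system
\begin{equation}\label{eq:system}
  \theta x=R(x),\qquad R\in\C[X_1,\dots,X_r]^r.
\end{equation}
Any finite set of regular series is covered by a single system. If $g(q)$ is regular, then so is $g(\rho q)$ for every $\rho\in\C^\times$.
\medskip

\noindent{\bf Examples.} The series $q$ is regular. The Eisenstein series $E_2$, $E_4$, $E_6$ are regular by Ramanujan's equations. If $u$ is regular and $u(0)\ne0$, then $1/u$ is regular, since $\theta(1/u)=-u^{-2}\theta u$.
\medskip

We begin with a change of variables in \eqref{eq:system}. Let $J$ be the Jacobian matrix of $R$ at $x(0)$.

\begin{Lemma}\label{lem:shift}
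Let $c$ be a positive integer, and write $x=\tilde x(q)+q^cy(q)$, where $\tilde x$ is a vector of polynomials of degree at most $c$ and $y(0)=0$. Then $\theta y=Q(q,y)$ for a vector of polynomials $Q(q,Y)$ with $Q(0,Y)=(J-c)Y$.
\end{Lemma}

\begin{proof}
The equation holds with
$$
  Q(q,Y)=q^{-c}\bigl(R(\tilde x+q^cY)-\theta\tilde x\bigr)-cY.
$$
Modulo $q^{c+1}$ we have $\tilde x\equiv x$, so that $R(\tilde x)\equiv\theta\tilde x$. We also have $R(\tilde x+q^cY)\equiv R(\tilde x)+q^cJY$. Both assertions about $Q$ follow.
\end{proof}

\begin{Lemma}\label{lem:quotient}
A quotient of two non-zero regular series is of the form $q^eg$, with $e\in\Z$ and $g$ regular.
\end{Lemma}

\begin{proof}
Let $P(x)$ be a non-zero regular series of order $e$, and apply Lemma \ref{lem:shift} with $c>e$. The polynomial $P(\tilde x+q^cY)$ is congruent to the series $P(x)$ modulo $q^c$, so it is divisible by $q^e$. Thus $q^{-e}P(x)$ lies in the $\theta$-stable algebra $\C[q,y]$. It is regular with non-zero constant term, and so its reciprocal is regular too.
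\end{proof}

Next we need a bound for the order of vanishing at $q=0$. Nesterenko's estimate \cite{Nesterenko} at such a singular point has a hypothesis on invariant ideals. We need only a polynomial bound, and we derive it without that hypothesis from the following two results.

\begin{enumerate}
\item[(G)] (Gabrielov \cite{Gabrielov}.) Let $\xi$ be a polynomial vector field on $\C^l$. There is a constant $C$, depending only on $l$ and the degree of $\xi$, with the following property. If $\xi$ does not vanish at a point, and a polynomial of degree at most $d$, where $d\ge1$, is not identically zero on the trajectory through that point, then its order of vanishing there along the trajectory is at most $Cd^{2l}$.
\item[(K)] (Koll\'ar \cite{Kollar}; see also \cite{Jelonek}.) Let $I\subset\C[X_1,\dots,X_l]$ be generated by polynomials of degree at most $d$. If $U$ vanishes on the zero set of $I$, then $U^e\in I$ for some $e\le\max(3,d)^l$.
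\end{enumerate}

\begin{Lemma}\label{lem:zero}
Let $g_0,\dots,g_s$ be regular series. There is a constant $B\ge1$ such that
$$
  \ord P(g_0,\dots,g_s)\le D^B
$$
for every $D\ge2$ and every polynomial $P$ of degree at most $D$ with $P(g_0,\dots,g_s)\neq0$.
\end{Lemma}

\begin{proof}
Write all the $g_j$ as polynomials in one solution of \eqref{eq:system}, and apply Lemma \ref{lem:shift} with $c\ge\|J\|+2$. Then $P(g_0,\dots,g_s)=P_1(q,y(q))$ for a polynomial $P_1(q,Y)$ of degree $O(D)$. Put $l=r+1$ and
$$
  \xi=q\frac\partial{\partial q}+\sum_{i=1}^rQ_i(q,Y)\frac\partial{\partial Y_i}.
$$
Let $V\subset\C^l$ be the common zero set of all $\xi^jP_1$, $j\ge0$. It is closed, and it is the union of the trajectories on which $P_1$ vanishes identically. For small $\varepsilon>0$, it is therefore disjoint from the circle
$$
  C_\varepsilon=\{(q,y(q)):\ |q|=\varepsilon\}.
$$

We claim that near the origin $V$ is contained in the hyperplane $q=0$. Put $\eta=Y-y(q)$. Along the flow of $\xi$ in real time $t$, we have
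$$
  \frac{dq}{dt}=q,\qquad
  \frac{d\eta}{dt}=(J-c)\eta+O\bigl((|q|+|\eta|)|\eta|\bigr).
$$
Fix $\varepsilon$ so small that $|\eta|$ is non-increasing as long as $|q|,|\eta|\le\varepsilon$. Suppose that points of $V$ with $q\ne0$ tend to the origin. Follow each of them until $|q|=\varepsilon$. The points so obtained lie in $V$, and their values of $\eta$ tend to $0$. They accumulate on $C_\varepsilon$, which is impossible. This proves the claim.

Let $I$ be the ideal generated by $\xi^jP_1$, $0\le j\le\mu$. Since $\xi$ has no zero with $q\ne0$, by (G) we can choose $\mu=O(D^{2l})$ so that the zero set $V'$ of $I$ agrees with $V$ off the hyperplane $q=0$. By the claim, every irreducible component of $V'$ through the origin lies in that hyperplane. Choose a polynomial $U$ with $U(0)\ne0$ that vanishes on the other components. The generators of $I$ have degree $O(D^{2l})$, so (K) gives
$$
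  (qU)^e\in I,\qquad e=O(D^{2l^2}).
$$
Now substitute $Y=y(q)$. The polynomial $(qU)^e$ becomes a series of order $e$, while $\xi^jP_1$ becomes $\theta^jP(g_0,\dots,g_s)$. As $\theta$ does not lower the order, we get $\ord P(g_0,\dots,g_s)\le e$.
\end{proof}

We now turn to the arithmetic. Let $g=\sum c_mq^m$ be a regular series with algebraic coefficients, written as a polynomial in a solution $(x_1,\dots,x_r)$ of \eqref{eq:system}. The $x_i$ need not have algebraic coefficients. Put $s=3r$. Let $p$ be a prime and $\zeta=e^{2\pi i/p}$, and assume that
\begin{equation}\label{eq:translates}
  g(q),\ g(\zeta q),\ \dots,\ g(\zeta^sq)
\end{equation}
satisfy no non-trivial homogeneous polynomial relation over $\C$. Let $B$ be the constant of Lemma \ref{lem:zero} for these series. For a large integer $T$, set $D=\lfloor T^{1/B}\rfloor$.

The number of monomials of degree $D$ in the series $d_Tg(\zeta^jq)$ is
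$$
  M=\binom{D+s}s\ge\frac{D^{3r}}{s!}.
$$
Let $\mathbf A$ be the $M\times(T+1)$ matrix whose rows list their coefficients of $1,q,\dots,q^T$. Its entries are algebraic integers. By Lemma \ref{lem:zero} and our assumption, the rows are linearly independent, so $\mathbf A$ has a non-zero minor $\Delta$ of order $M$. Each entry is a sum of at most $(T+1)^D$ products of $D$ numbers $\zeta^{jm}d_Tc_m$. Hence every conjugate of $\Delta$ satisfies
\begin{equation}\label{eq:upper}
  \frac1M\log|\sigma(\Delta)|\le\log M+D\log(T+1)+DS_g(T).
\end{equation}

For a bound in the other direction, put $\varpi=\zeta-1$. The binomial theorem gives, coefficient by coefficient,
$$
  g(\zeta^jq)=\sum_{i=0}^\infty(\zeta^j-1)^i\binom\theta i g.
$$
The operator $\binom\theta i$ multiplies $q^m$ by the integer $\binom mi$, and $\varpi$ divides $\zeta^j-1$. Thus, modulo $\varpi^{D^2}$ and $q^{T+1}$, each of our monomials is a $\Z[\zeta]$-linear combination of the products
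$$
  d_T^D\,\binom\theta{i_1}g\cdots\binom\theta{i_D}g,\qquad i_1+\dots+i_D<D^2.
$$
By \eqref{eq:system}, the series $\theta^ig$ is a polynomial of degree $O(i+1)$ in $x_1,\dots,x_r$. The products are therefore polynomials of degree $O(D^2)$, and they span a complex vector space of dimension $O(D^{2r})$. For large $T$, this dimension is at most $M/2$. It follows that
$$
  \mathbf A=\mathbf A_0+\varpi^{D^2}\mathbf A_1,
  \qquad \operatorname{rank}\mathbf A_0\le M/2,
$$
where the entries of $\mathbf A_0$ and $\mathbf A_1$ are algebraic integers.

Expand $\Delta$ by linearity in each row. The terms that use more than $M/2$ rows of $\mathbf A_0$ vanish, so $\varpi^{D^2\lceil M/2\rceil}$ divides $\Delta$. The geometric mean of the absolute values of the conjugates of $\varpi$ is $p^{1/(p-1)}$. Since $\Delta\ne0$, taking norms and using \eqref{eq:upper} gives
$$
  \frac{D^2\log p}{2(p-1)}\le\log M+D\log(T+1)+DS_g(T).
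$$
Therefore $S_g(T)\gg T^{1/B}$.

Replacing $g$ by $q^eg$ only shifts $T$, and it does not affect the assumption on \eqref{eq:translates}. In view of Lemma \ref{lem:quotient}, we have proved the following criterion.

\begin{Theorem}\label{thm:criterion}
Let $g$ be a quotient of two non-zero regular series, and suppose that $g$ has algebraic coefficients. There is an integer $s$, depending only on $g$, with the following property. If for some prime $p$ the series $g(e^{2\pi ij/p}q)$, $0\le j\le s$, satisfy no non-trivial homogeneous polynomial relation over $\C$, then $S_g(T)\ge T^\delta$ for some $\delta>0$ and all large $T$.
\end{Theorem}

\noindent{\bf Remark.} For $g=E_4$ the size is $O(\log T)$, and the hypothesis fails for every $p$. The translates are modular forms on a common congruence subgroup, so any three of them satisfy a homogeneous relation. The reason is that $\tau\mapsto\tau+1/p$ commensurates $SL(2,\Z)$. We shall see that a non-arithmetic lattice behaves in the opposite way.

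\section{Translates of a geodesic}\label{sec:geodesic}

From here until Theorem \ref{thm:main}, the lattice $\Gamma$ is non-arithmetic. We also assume that $\Gamma$ is neat, so that it is torsion-free and its cusp stabilizers are unipotent. In particular, the stabilizer of $\infty$ is $\Gamma\cap N$.

This second assumption costs nothing. Every lattice in $G$ has a neat subgroup of finite index \cite[Theorem 6.11]{Raghunathan}. Passing to it replaces $A$ by a finite cover and, after rescaling, replaces $f_a(q)$ by $f_a(q^b)$ for some positive integer $b$. Assertion \eqref{eq:main} for the subgroup thus implies it for the original lattice, with $\Sigma$ replaced by its image.

A \emph{sub-ball} is a complex totally geodesic submanifold of $\B$ of positive dimension. We call it \emph{special} if its stabilizer in $\Gamma$ acts on it with finite covolume. Let $\Sigma\subset A$ be the set of classes of those $a$ for which $\D_a$ lies in a special sub-ball other than $\B$.

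\begin{Lemma}\label{lem:sigma}
The set $\Sigma$ is a finite union of translates of proper abelian subvarieties of $A$.
\end{Lemma}

\begin{proof}
Since $\Gamma$ is not arithmetic, the maximal proper special sub-balls fall into finitely many $\Gamma$-orbits \cite{BFMS,BU}. A sub-ball containing some $\D_a$ has the form
$$
  \B_E=\{(w,z)\in\B:\ z\in E\}
$$
for a complex affine subspace $E$ of $\C^{n-1}$. It is preserved by $\nu(0,1)$. Hence, if it is special, $\infty$ is a cusp of its stabilizer. The stabilizer has finitely many classes of cusps, so the sub-balls $\B_E$ in one $\Gamma$-orbit fall into finitely many orbits of $\Gamma\cap N$. Moreover, the stabilizer of $\B_E$ in $\Gamma\cap N$ acts cocompactly on the horospheres of $\B_E$ at $\infty$. The image of $E$ in $A$ is therefore a translate of a complex subtorus.
\end{proof}

Let $H\subset G$ be the copy of $SL(2,\R)$ that acts on the coordinates $(v_0,v_n)$ and fixes the others. It acts on $\D_0$ by the usual fractional linear transformations. We shall use three known results.

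\begin{enumerate}
\item[(R)] (Ratner \cite{Ratner}.) In the quotient of a connected Lie group by a lattice, the closure of an orbit of a subgroup generated by one-parameter unipotent subgroups is an orbit of a closed connected subgroup $L$ containing it. This orbit carries a finite $L$-invariant measure.
\item[(C)] (Chen and Greenberg \cite[\S4.4]{CG}.) A connected Lie subgroup of $G$ with no fixed point in $\B\cup\partial\B$ preserves a totally geodesic submanifold, on which it induces the whole identity component of the isometry group. A totally geodesic submanifold of $\B$ is either complex or totally real.
\item[(M)] (Margulis \cite[Chapter IX]{Margulis}.) A non-arithmetic lattice in $G$ has finite index in its commensurator.
\end{enumerate}

\begin{Lemma}\label{lem:dense}
Let $a\notin\Sigma$ and $s\ge0$. For a prime $p$, put $\nu_j=\nu(a,j/p)$. If $p$ is large enough, then the set
$$
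  \{(\Gamma\nu_0\gamma,\dots,\Gamma\nu_s\gamma):\ \gamma\in H\}
$$
is dense in $(\Gamma\backslash G)^{s+1}$.
\end{Lemma}

\begin{proof}
Put $\Gamma_j=\nu_j^{-1}\Gamma\nu_j$. By (R), the closure is an orbit of a closed connected subgroup $L\subset G^{s+1}$ containing the diagonal copy of $H$, and $\Gamma_L=L\cap\prod\Gamma_j$ is a lattice in $L$. We must show that $L=G^{s+1}$. We will twice use the fact that if a continuous surjective homomorphism from $L$ to a Lie group sends $\Gamma_L$ into a discrete subgroup, then that subgroup is a lattice. This is seen by pushing forward the finite invariant measure.

Let $L_j$ be the $j$th projection of $L$. It contains $H$, so it has no fixed point in $\B\cup\partial\B$. Let $\B'$ be the submanifold given by (C). As $\B'$ is $H$-invariant, its closure contains the limit set $\partial\D_0$ of $H$. Hence $\B'$ contains $\D_0$, and it is a sub-ball. The group $L$ maps onto $\Aut(\B')$, and $\Gamma_L$ maps into the image of the stabilizer of $\B'$ in $\Gamma_j$. This image is discrete, because $\Gamma_j$ acts properly discontinuously on $\B$. So it is a lattice, and $\nu_j\B'$ is a special sub-ball containing $\D_a$. Since $a\notin\Sigma$, we get $\B'=\B$ and $L_j=G$.

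Suppose that $L\ne G^{s+1}$. The Lie algebra $\mathfrak g$ of $G$ is simple. By Goursat's lemma, there are $i\ne j$ such that the projection of the Lie algebra of $L$ to the factors $i$ and $j$ is the graph of an automorphism of $\mathfrak g$. This automorphism is the identity on the Lie algebra of $H$, so it is induced by an isometry $\beta$ of $\B$ commuting with $H$. Then $\beta$ preserves $\D_0$ and commutes with all its automorphisms, so it fixes $\D_0$ pointwise. In particular, $\beta$ is not antiholomorphic, and we may take $\beta\in G$.

Modulo the center of $G$, the $i$th projection of $\Gamma_L$ lies in $\Gamma_i\cap\beta^{-1}\Gamma_j\beta$. This intersection is therefore a lattice, and
$$
  \kappa=\nu_j\beta\nu_i^{-1}
$$
commensurates $\Gamma$. By (M), we have $\kappa^e\in\Gamma$ for a positive integer $e$ depending only on $\Gamma$. Now $\kappa$ preserves $\D_a$ and acts on it by $\tau\mapsto\tau+(j-i)/p$. Thus $\kappa^e$ fixes $\infty$, and it lies in $\Gamma\cap N$. Its action on $\D_a$ shows that
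$$
  \kappa^e=\nu(0,e(j-i)/p).
$$
Hence $p$ divides $e(j-i)$, which is impossible for $p>\max(e,s)$.
\end{proof}

In particular, for $a\notin\Sigma$ the image of $\D_a$ is dense in $\Gamma\backslash\B$. So $\D_a$ lies in neither the zero set nor the polar set of a non-zero automorphic form $f$, and $f_a$ is a non-zero meromorphic function of $\tau$. The next lemma is a counterpart of the independence theorems for Fuchsian functions in \cite{CFN}.

\begin{Lemma}\label{lem:independent}
Let $f$ be a non-constant automorphic form, $a\notin\Sigma$, and $s\ge0$. For every large prime $p$, the functions $f_a(\tau+j/p)$, $0\le j\le s$, satisfy no non-trivial homogeneous polynomial relation over $\C$.
\end{Lemma}

\begin{proof}
Put $v_*=(i,0,1)$. Let $\Omega\subset\Gamma\backslash G$ be the open set of cosets $\Gamma\beta$ such that $F$ is holomorphic at $\beta v_*$, and define $\Psi(\Gamma\beta)=F(\beta v_*)$ on $\Omega$. The orbit $Gv_*$ is the real hypersurface $h(v)=-1$, and $F$ is not constant. Hence the continuous function $\Psi$ takes infinitely many values.

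If $\gamma\in H$ has lower row $(c,d)$, then
$$
  \Psi(\Gamma\nu_j\gamma)=(ci+d)^{-k}f_a(\gamma i+j/p)
$$
whenever the left side is defined. The first factor does not depend on $j$. So a homogeneous polynomial $P$ that vanishes on the functions $f_a(\tau+j/p)$ also vanishes on the tuples $(\Psi(\Gamma\nu_j\gamma))_j$. By Lemma \ref{lem:dense}, it vanishes on $\Psi(\Omega)^{s+1}$. Therefore $P=0$.
\end{proof}

\section{Expansions at the cusp}\label{sec:cusp}

It remains to show that $f_a$ belongs to the class of series studied in Section \ref{sec:approach}. We use the compactifications of $X=\Gamma\backslash\B$ established for arbitrary lattices by Mok \cite{Mok}.

The manifold $X$ is Zariski open in a smooth projective variety $\overline X$ whose boundary is a disjoint union of abelian varieties. The component at $\infty$ is $A$. Near a point of it, $(e^{2\pi iw},z)$ are local coordinates, and $A$ is given by the vanishing of the first. The boundary components can be contracted to points of a normal projective variety. Since $n\ge2$, every meromorphic function on $X$ extends across these points, and so it is a rational function.

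\begin{Lemma}\label{lem:regular}
If $f$ is a non-zero automorphic form and $a\notin\Sigma$, then near $q=0$ the function $f_a$ is a quotient of two non-zero regular series.
\end{Lemma}

\begin{proof}
Let $o\in A\subset\overline X$ be the class of $a$. Choose rational functions $t_0,\dots,t_{n-1}$ that form local coordinates at $o$, with $t_0$ a local equation of $A$. Put
$$
  \omega_0=\frac{dt_0}{t_0},\qquad \omega_j=dt_j\quad(1\le j<n).
$$
Write $\omega_0\wedge\dots\wedge\omega_{n-1}=\psi\,dw\wedge dz_1\wedge\dots\wedge dz_{n-1}$. Then $\psi$ is an automorphic form of weight $n+1$, holomorphic and non-zero at $o$. The quotient $f^{n+1}/\psi^k$ is a rational function. It follows that $f$ is meromorphic along the boundary and has an algebraic divisor on $\overline X$.

If $k\ne0$, choose a rational function $t$ with the same divisor as $f$ near $o$, and set $\phi=f/t$. If $k=0$, set $t=f$ and $\phi=\psi$. In either case $\phi$ is an automorphic form of some weight $k'\ne0$, holomorphic and non-zero at $o$, and $f$ equals $t\phi$ or $t$. Let $\Phi$ be the homogeneous function corresponding to $\phi$, and put $\omega_n=d\Phi/\Phi$.

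Use the coordinates $v=e^\lambda(w,z,1)$ on the cone $h(v)<0$. Then $\omega_n=-k'd\lambda+d\phi/\phi$. The forms $\omega_0,\dots,\omega_n$ are obtained from $dw,dz_1,\dots,dz_{n-1},d\lambda$ by a matrix of functions of $(e^{2\pi iw},z)$ that is holomorphic and invertible at $o$. Let $\nabla$ be the flat connection of the vector space $\C^{n+1}$, and write
$$
  \nabla\omega_i=\sum_{j,l}\gamma_{ijl}\,\omega_j\otimes\omega_l.
$$
Both $\nabla$ and the $\omega_i$ are invariant under $\Gamma$ and under scalars. So the $\gamma_{ijl}$ are meromorphic functions on $X$, and hence rational. The functions $e^\lambda$, $e^\lambda w$, $e^\lambda z_j$ are linear, which gives
$$
  \nabla d\lambda=-d\lambda\otimes d\lambda,\qquad
  \nabla dw=-d\lambda\otimes dw-dw\otimes d\lambda,
$$
and the same formula with $z_j$ in place of $w$. The coefficients here are constant. Hence the $\gamma_{ijl}$ are holomorphic at $o$.

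Choose an affine open neighborhood $U$ of $o$ on which the $t_j$ and $\gamma_{ijl}$ are regular functions and $dt_0,\dots,dt_{n-1}$ form a basis of the $1$-forms. For $b\in\mathcal O(U)$ we then have $db=\sum_{j<n}b_j\omega_j$ with $b_j\in\mathcal O(U)$.

Now restrict everything to the straight line $v(\tau)=(\tau+i|a|^2,a,1)$, and put $u_i=\omega_i(v'(\tau))/(2\pi i)$. The restrictions of the functions $b\in\mathcal O(U)$ and of $\phi$ are convergent power series in $q$, and so are the $u_i$. As $v''(\tau)=0$, they satisfy
$$
  \theta b=\sum_{j<n}b_ju_j,\qquad
  \theta u_i=\sum_{j,l}\gamma_{ijl}u_ju_l,\qquad
  \theta\phi=u_n\phi.
$$
They therefore generate a finitely generated $\theta$-stable algebra, and all of them are regular. Finally, $t$ is a quotient of two non-zero elements of $\mathcal O(U)$. Neither restricts to zero, because the image of $\D_a$ is dense in $X$.
\end{proof}

Now let $f$ be non-constant and $a\notin\Sigma$. Suppose that $g(q)=\alpha f_a(\rho q)$ has algebraic coefficients for some $\alpha,\rho\in\C^\times$. By Lemma \ref{lem:regular}, $g$ is a quotient of non-zero regular series. Let $s$ be the integer of Theorem \ref{thm:criterion}, and choose $p$ by Lemma \ref{lem:independent}. A homogeneous relation among the series $g(e^{2\pi ij/p}q)$ would give one among the functions $f_a(\tau+j/p)$, so there is none. Theorem \ref{thm:criterion} applies. Together with Lemma \ref{lem:sigma} and the reduction to neat lattices, this proves our main result.

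\begin{Theorem}\label{thm:main}
Let $n\ge2$, and let $\Gamma\subset SU(n,1)$ be a non-arithmetic lattice with a cusp at $\infty$. There is a finite union $\Sigma\subset A$ of translates of proper abelian subvarieties with the following property. For every non-constant automorphic form $f$ and every $a\notin\Sigma$, the function $f_a$ has a Laurent expansion in $q$. If $\alpha,\rho\in\C^\times$ and $g(q)=\alpha f_a(\rho q)$ has algebraic coefficients, then there is a $\delta>0$ such that
$$
  S_g(T)\ge T^\delta
$$
for all sufficiently large $T$.
\end{Theorem}

\begin{Corollary}\label{cor:arithmetic}
Let $\Gamma\subset SU(n,1)$, $n\ge2$, be a lattice with a cusp at $\infty$, and let $f$ be a non-constant automorphic form on $\Gamma$. Suppose that for all $a$ in a set with Zariski dense image in $A$, some non-zero multiple of $f_a$ is a series $\sum c_mq^m$ whose coefficients are algebraic integers, with conjugates of at most polynomial growth in $m$. Then $\Gamma$ is arithmetic. For $n=2$, infinitely many points of $A$ suffice.
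\end{Corollary}

\begin{proof}
If $\Gamma$ were not arithmetic, one of the points would lie outside $\Sigma$. The size at that point is $O(\log T)$, which contradicts Theorem \ref{thm:main}.
\end{proof}

When the coefficients are rational or imaginary quadratic, the growth has to come from the denominators.

\begin{Corollary}\label{cor:denominators}
Let $\Gamma$ and $\Sigma$ be as in Theorem \ref{thm:main}. Let $f$ be a non-zero holomorphic automorphic form of weight $k>0$, and let $a\notin\Sigma$. If the coefficients of $f_a$ lie in $\Q$ or in an imaginary quadratic field, then
$$
  d_T\ge\exp(T^\delta)
$$
for some $\delta>0$ and all large $T$.
\end{Corollary}

\begin{proof}
Put $y=\Im w-|z|^2$. The function $y^{k/2}|f|$ is $\Gamma$-invariant. By Koecher's principle $f$ is bounded near each cusp, so this function grows at most exponentially with the distance from a base point of $\Gamma\backslash\B$. The horosphere $y=1$ has compact image, and a point with $y<1$ is at distance $O(\log(1/y))$ from it. Thus $|f_a(\tau)|\ll(\Im\tau)^{-C}$ for some $C$ when $\Im\tau<1$. Cauchy's estimate at $\Im\tau=1/m$ shows that the $m$th coefficient is $O(m^C)$. Its conjugates have the same absolute value. Hence $S_{f_a}(T)\le\log d_T+O(\log T)$, and the assertion follows from Theorem \ref{thm:main}.
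\end{proof}

\noindent{\bf Example.} Consider the integrals
$$
  \int\bigl(x(x-1)(x-\lambda_1)(x-\lambda_2)\bigr)^{-1/4}(x-\lambda_3)^{-5/12}\,dx,
$$
which correspond to the weights $(3,3,3,3,5,7)/12$ in \cite{DM}. Their monodromy group is a non-uniform, non-arithmetic lattice acting on the three-dimensional ball, and $\lambda_1,\lambda_2,\lambda_3$ are automorphic functions on it. Here $A$ is an abelian surface, and $\Sigma$ consists of finitely many elliptic curves and points. At every $a\notin\Sigma$, no non-constant rational function of the $\lambda_i$ has an expansion of size $T^{o(1)}$, however $q$ is scaled. At the same points, no non-zero holomorphic form of positive weight has an expansion with integer coefficients.

\end{document}
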